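\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\co}{\colon\thinspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{The sharp rate of systolic freedom modulo 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge3$, the largest possible product of the mod~$2$ systoles of dimension $1$ and codimension $1$, among manifolds of bounded local geometry and volume $V$, has order $V\log V$. For the systoles of dimensions $k$ and $n-k$ with $2\le k\le n-2$, the order is $V^2$ up to logarithmic factors, and exactly $V^2$ if $3\le k\le n-3$ and $n\ge7$. In particular, power law systolic freedom modulo~$2$ occurs in dimension $4$.
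\end{abstract}

\maketitle

\section{Results}
\label{sec:intro}

Let $M$ be a closed triangulated $n$-manifold, and let $V=\Vol(M)$ count its $n$-simplices. Homology and cohomology have coefficients in $\Z/2$ unless we say otherwise. The \emph{weight} $|z|$ of a chain or cochain $z$ is the size of its support, and the \emph{systole} $\sys_k(M)$ is the least weight of a homologically non-trivial $k$-cycle. Assuming $H_k(M)\neq0$, we ask how large the product
\begin{equation*}
\label{eq:sys}
\sys_k(M)\cdot\sys_{n-k}(M) \tag{$\star$}
\end{equation*}
can be in terms of $V$. One speaks of \emph{systolic freedom} when it grows faster than $V$.

For $k=1$, Freedman~\cite{Fre} found examples in which \eqref{eq:sys} has order $V\sqrt{\log V}$. Alpert, Balitskiy, and Guth~\cite{ABG} bounded \eqref{eq:sys} by $c(n,\eps)V^{1+\eps}$. They observed that their argument gives the rate $V\exp(2(\log V)^{1/\sqrt2})$, and suggested that a polylogarithmic factor should be enough. We improve both bounds until they meet.

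\begin{theorem}
\label{thm:main}
Let $n\ge3$.
\begin{enumerate}
\item Every closed triangulated $n$-manifold $M$ with $H_1(M)\ne0$ satisfies
\[
\sys_1(M)\cdot\sys_{n-1}(M)\le 10(n+1)\Vol(M)\log\Vol(M).
\]
\item There is $c=c(n)>0$ such that for every large $V$ there is a closed connected triangulated $n$-manifold $M$ with $H_1(M)=\Z/2$ and
\[
\Vol(M)\le V,\qquad \sys_1(M)\ge c\log V,\qquad \sys_{n-1}(M)\ge cV.
\]
\end{enumerate}
\end{theorem}

For other $k$, counting simplices bounds \eqref{eq:sys} by $c(n)V^2$. Freedman and Hastings~\cite{FH} used quantum codes to attain this bound, up to logarithmic factors, when $k\ge4$ and $n-k\ge7$. Fr\k{a}czyk and Lowe~\cite{FL} obtained power law freedom for $k=2$, $n=16$. We treat all pairs $(k,n)$, including the cases $k=2,3$ left open in~\cite{ABG}.

\begin{theorem}
\label{thm:higher}
Let $2\le k\le n-2$. There are constants $c>0$, $C\ge0$ depending on $n$, and closed connected triangulated $n$-manifolds $M$ of arbitrarily large volume $V$, such that $H_k(M)\neq0$ and
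\[
\min\{\sys_k(M),\sys_{n-k}(M)\}\ge \frac{cV}{(\log V)^C}.
\]
If $3\le k\le n-3$ and $n\ge7$, one can take $C=0$.
\end{theorem}

So power law freedom occurs precisely when $2\le k\le n-2$. Our methods do not determine the exact order of \eqref{eq:sys} in the following cases.

\begin{question}
Can the logarithmic factor in Theorem~\ref{thm:higher} be removed when $k\in\{2,n-2\}$, or when $(k,n)=(3,6)$?
\end{question}

\subsection*{The discrete setting}
The upper bound holds for arbitrary complexes, in terms of two invariants from~\cite{ABG}. Let $M$ be a finite simplicial $n$-complex and $0\ne\alpha\in H^1(M)$.
\begin{itemize}
\item $\sys^\alpha(M)$ is the length of a shortest loop on which $\alpha$ is non-zero.
\item $\cut^\alpha(M)$ is the least number of $(n-1)$-simplices in a subcomplex $H$ of dimension at most $n-1$ such that $\alpha$ vanishes on $M\setminus H$.
\end{itemize}

\begin{theorem}
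\label{thm:discrete}
If $M$ has $V\ge3$ simplices of dimension $n$, then
\[
\sys^\alpha(M)\cdot\cut^\alpha(M)\le10(n+1)V\log V.
\]
\end{theorem}

For a closed manifold, the exact sequence
\begin{equation}
\label{eq:dual}
H_{n-1}(H)\to H_{n-1}(M)\to H_{n-1}(M,H)\cong H^1(M\setminus H)
\end{equation}
shows that any such $H$ supports a cycle Poincar\'e dual to $\alpha$. Hence Theorem~\ref{thm:discrete} implies the first part of Theorem~\ref{thm:main}.

\subsection*{The continuous setting}
On a closed Riemannian manifold, systoles are defined by the volumes of Lipschitz cycles. \emph{Bounded local geometry} means that the sectional curvatures lie in $[-1,1]$ and the injectivity radius is at least $1$. The manifolds in Theorems~\ref{thm:main}(2) and~\ref{thm:higher} are smooth, and they carry metrics of bounded local geometry that obey the same estimates with other constants. The Riemannian upper bound requires much less than bounded geometry.

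\begin{theorem}
\label{thm:continuous}
Let $M$ be a closed Riemannian $n$-manifold and $0\neq\alpha\in H^1(M)$. If $N$ closed balls of radius $\sys^\alpha(M)/4$ cover $M$, then
\[
\sys^\alpha(M)\cdot\sys_{n-1}(M)\le8\Vol(M)\log(1+N).
\]
In particular, if $\sys_1(M)\ge2$ and all balls of radius $1/4$ have volume at least $v>0$, then
\[
\sys_1(M)\cdot\sys_{n-1}(M)\le8\Vol(M)\log\left(1+\frac{\Vol(M)}{v}\right).
\]
\end{theorem}

Bounded local geometry implies the last two hypotheses with $v=v(n)$, so $V\log V$ is the sharp rate here as well. The macroscopic estimate of~\cite{ABG} also assumes an upper bound on the volumes of unit balls. Its authors ask whether the two hypotheses above suffice for almost-rigidity, and whether $\sys_1\ge2$ suffices alone. Theorem~\ref{thm:continuous} answers the first question positively. The answer to the second is negative.

\begin{theorem}
\label{thm:free}
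Let $M$ be a closed connected smooth manifold of dimension $n\ge3$ with $H_1(M)\ne0$. There is $V_0$ such that $M$ admits Riemannian metrics with $\Vol(M)\le V_0$, $\sys_1(M)\ge2$, and $\sys_{n-1}(M)$ arbitrarily large.
\end{theorem}

Scaling these metrics up slowly gives a sequence with $\sys_1\ge2$ and $\Vol\to\infty$ in which $\sys_1\cdot\sys_{n-1}$ exceeds any prescribed function of the volume. The theorem also says that every such $M$ is $(1,n-1)$-systolically free modulo~$2$. This was known for $S^1\times S^2$~\cite{Fre} and $\mathbb{RP}^3\#\mathbb{RP}^3$~\cite{Chen}, and the case of $\mathbb{RP}^3$ is listed as open in~\cite{KS}.

\subsection*{Structure of the paper}
Section~\ref{sec:discrete} proves Theorems~\ref{thm:discrete} and~\ref{thm:main}. The upper bound replaces the minimal hypersurfaces of~\cite{ABG} by the ``region growing'' method from the theory of algorithms~\cite{Awe,GVY}; compare~\cite{Kom} for odd cycles in graphs. The examples come from expander graphs and, in dimension $3$, a choice of surgery coefficients. Section~\ref{sec:continuous} proves Theorems~\ref{thm:continuous} and~\ref{thm:free}, and Section~\ref{sec:higher} proves Theorem~\ref{thm:higher}.

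\section{Proofs in the discrete case}
\label{sec:discrete}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
Put $R=\sys^\alpha(M)$ and $\rho=\lfloor R/2\rfloor-1$, so that $2\rho+1<R\le2\rho+3$. Removing the $(n-2)$-skeleton and all proper faces of $n$-simplices leaves a disjoint union of open cells, so $\cut^\alpha(M)\le(n+1)V$. If $\rho<\log V$, then $R\le5\log V$ and we are done. Assume $\rho\ge\log V$; then $R\le5\rho$.

We partition the $n$-simplices into clusters, one cluster at a time. Form the graph whose nodes are the unassigned $n$-simplices, adjacent when they share an $(n-1)$-face. Choose a node $\sigma$, and let $B_r$ be the ball of radius $r$ about $\sigma$ in this graph. Since $|B_0|=1$ and $|B_\rho|\le V$, some $r<\rho$ satisfies $|B_{r+1}|\le V^{1/\rho}|B_r|$. Make $B_r$ the next cluster. Each $(n-1)$-face that it shares with a later cluster belongs to a simplex of $B_{r+1}\setminus B_r$. The number of such faces is therefore at most
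\[
(n+1)(V^{1/\rho}-1)|B_r|\le\frac{2(n+1)\log V}{\rho}|B_r|.
\]

Let $H$ consist of the $(n-2)$-skeleton and the $(n-1)$-faces shared by different clusters. It has at most $2(n+1)V(\log V)/\rho$ simplices of dimension $n-1$. A component of $M\setminus H$ is an open cell or lies in the union of the closed simplices of one cluster. In that union, every vertex is within $r+1\le\rho$ edges of a fixed vertex of $\sigma$. So its first homology is generated by loops of length at most $2\rho+1<R$, and $\alpha$ vanishes on it. Multiplying the bound for $H$ by $R\le5\rho$ finishes the proof.
\end{proof}

We turn to the examples. The \emph{degree} of a complex is the largest valence in its $1$-skeleton. The symbol $\lesssim$ hides factors that depend only on dimensions and on degree bounds. The first two lemmas are standard; compare~\cite{FH}.

\begin{lemma}[Small duals]
\label{lem:dual}
In a compact triangulated manifold $N$ of bounded degree, every cycle $b$ relative to $\partial N$ is dual to a simplicial cocycle of weight $\lesssim|b|$.
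\end{lemma}
\begin{proof}
The dual class vanishes off the support of $b$. So it has a representative that vanishes on the subcomplex of simplices disjoint from that support.
\end{proof}

\begin{lemma}[Thickening]
\label{lem:thick}
Let $X$ be a finite simplicial complex of dimension at most $k$ and degree at most $D$, and let $p\ge2k$. There is a smooth $p$-dimensional handlebody $W\supset X$, with a handle $h_\sigma$ of index $\dim\sigma$ for each simplex $\sigma$, such that:
\begin{enumerate}
\item two handles meet only if one of their simplices is a face of the other;
\item for each subcomplex $L$, the union of its handles deformation retracts to $L$;
\item every handle, together with its neighbors, is a copy of one of finitely many models, which depend only on $p$ and $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Color the vertices with $D^2+1$ colors so that distinct vertices at distance at most $2$ get different colors. This defines a map from $X$ to the $k$-skeleton $K$ of a fixed simplex, injective on each closed star. Map $K$ linearly to $\mathbb R^p$ with its vertices in general position. Two simplices with a common vertex have at most $2k+1\le p+1$ vertices in total, so this map is an immersion. Pull back a regular neighborhood along it. The result has the usual handle decomposition: balls around the vertices, thinner tubes around the remaining parts of the edges, and so on. Let $h_\sigma$ be a copy of the handle of the image of $\sigma$ in $K$, attached to the handles of the faces of $\sigma$ as it is in the thickening of $K$. Injectivity on stars ensures that the attachments do not interfere with each other.
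\end{proof}

Since there are finitely many models, $W$ has a triangulation of bounded degree in which each handle is a subcomplex with $\lesssim1$ simplices. For the same reason, after rounding corners and rescaling, $\partial W$ has a metric of bounded local geometry that is uniformly bi-Lipschitz to the simplicial one. By the Federer--Fleming deformation theorem, its Riemannian and simplicial systoles are comparable (see~\cite[Section~1.1]{FH}). We therefore estimate only the simplicial ones. Finally, the acyclic carrier theorem and property (2) give a chain homotopy equivalence between $W$ and $X$ in which the maps, the homotopies, and their transposes multiply weights by $\lesssim1$.

Next we need a suitable $2$-complex. Complexes with large cocycles and long cycles can be found among Ramanujan complexes~\cite{KKL,EKZ}. We give a more elementary construction. It uses the mapping telescope of a tower of expanders, a device that also appears in~\cite[Section~9]{ALSY}, and the matrix norm argument of Margulis~\cite{Mar}.

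\begin{lemma}[An expanding complex]
\label{lem:complex}
For every large $m$ there is a connected simplicial $2$-complex $X$ of bounded degree, with $\lesssim27^m$ simplices and $\pi_1(X)=\Z/2$, in which every non-trivial $1$-cycle has weight at least $m/2$ and every non-trivial $1$-cocycle has weight $\gtrsim27^m$.
\end{lemma}
\begin{proof}
Let $\Gamma_j$ be the Cayley graph of $\SL_2(\Z/3^j)$ with respect to
\[
a=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\2&1\end{pmatrix}.
\]
It is connected and has $24\cdot27^{j-1}$ vertices. The matrices $a,b$ generate a subgroup of finite index in $\SL_2(\Z)$, so Selberg's theorem makes these graphs expanders~\cite[Chapter~4]{Lub}. That is, for some absolute $h>0$, at least $h|S|$ edges leave any set $S$ containing at most half of the vertices.

The distance from $g$ to $-g$ in $\Gamma_j$ is at least $j$. Indeed, a word $w$ of length less than $j$ in $a^{\pm1},b^{\pm1}$ has entries of absolute value at most $3^{j-1}$, and its diagonal entries are $1$ modulo $4$. So $w+I$ is non-zero and its entries are less than $3^j$ in absolute value. Hence $w\not\equiv-I\pmod{3^j}$.

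Let $Y$ be the union of the mapping cylinders of the reduction maps
\[
\Gamma_m\to\Gamma_{m-1}\to\dots\to\Gamma_1\to\text{point}.
\]
Cut its squares along diagonals, invariantly under $g\mapsto-g$. Then $Y$ is contractible, has bounded degree, and has $\lesssim27^m$ simplices. Let $\widetilde X$ be the double of $Y$ along $\Gamma_m$, which is simply connected. Let $\tau$ exchange the two copies of $Y$ and act by $g\mapsto-g$ on every level. This involution is free. We set $X=\widetilde X/\tau$. In other words, $X$ is $Y$ with $g$ and $-g$ identified on the top level $\Gamma_m$.

A non-trivial loop in $X$ lifts to a path from some vertex $x$ to $\tau x$, and this path must meet $\Gamma_m$. If its length is less than $m/2$, it visits only levels numbered $j=\lceil m/2\rceil$ or higher. Reducing modulo $3^j$ then gives a path of length less than $j$ from some $g$ to $-g$ in $\Gamma_j$, which is impossible.

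A non-trivial cocycle $u$ on $X$ pulls back to a coboundary $\delta f$ on $Y$. A path from $g$ to $-g$ in $\Gamma_m$ projects to a non-trivial loop, so $f(g)\ne f(-g)$. Thus $f$ equals $1$ on exactly half of the vertices of $\Gamma_m$. By expansion, $|u|\gtrsim27^m$.
\end{proof}

It remains to pass to a manifold without creating new first homology. For a related passage from $2$-complexes to rational homology $3$-spheres, see Zung~\cite{Zung}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Take $X$ from Lemma~\ref{lem:complex}, thicken it to a handlebody $W$ of dimension $n+1\ge4$, and put $M=\partial W$. Then $\Vol(M)\lesssim27^m$. Consider the exact sequence
\[
H_2(W)\to H_2(W,M)\to H_1(M)\to H_1(W)\to H_1(W,M).
\]
The last group is $H^n(X)=0$, so $M$ is connected and $H_1(M)\to H_1(W)$ is onto. If $n\ge4$, then also $H_2(W,M)=H^{n-1}(X)=0$, so $H_1(M)\cong H_1(W)$.

If $n=3$, the same conclusion holds provided that the mod~$2$ intersection form on $H_2(W)$ is non-degenerate. We arrange this by changing framings. The group $H_2(W)$ is the space of $2$-cycles of $X$. By Gaussian elimination it has a basis $z_1,\dots,z_s$ for which there are triangles $\sigma_1,\dots,\sigma_s$ with $\sigma_i$ occurring in $z_i$ and in no other $z_j$. Adding one twist to the framing of $h_{\sigma_i}$ changes $z_i\cdot z_i$ by $1$ and leaves the other entries of the intersection matrix unchanged. If the leading principal minor of size $i-1$ equals $1$, this twist changes the minor of size $i$. So we can make all these minors equal to $1$, one after another. Each handle is twisted at most once, so the list of models stays finite.

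In either case $H_1(M)\cong H_1(X)=\Z/2$. A non-trivial $1$-cycle $z$ in $M$ gives a non-trivial cycle of weight $\lesssim|z|$ in $X$. Hence $\sys_1(M)\gtrsim m$.

For the other systole, we copy the $1$-skeleton of $X$ into $M$. For each vertex $x$ choose a vertex of $M\cap h_x$. For each edge $e=xy$, join the chosen vertices by a simple edge path in $M\cap(h_x\cup h_e\cup h_y)$. This set is connected, because it is obtained from an $n$-sphere by deleting thin neighborhoods of sets of codimension at least $2$. The resulting map $\iota\co X^{(1)}\to M$ is homotopic in $W$ to the inclusion, and it traverses each edge of $M$ a bounded number of times. By Lemma~\ref{lem:dual}, a non-trivial $(n-1)$-cycle $z$ in $M$ gives a non-trivial $1$-cocycle $u$ with $|u|\lesssim|z|$. Then $\iota^*u$ is a non-trivial cocycle on $X$, so
\[
27^m\lesssim|\iota^*u|\lesssim|u|\lesssim|z|.
\]
Given $V$, we take $m$ with $27^m$ comparable to $V$ and $\Vol(M)\le V$.
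\end{proof}

\section{Proofs in the continuous case}
\label{sec:continuous}

\begin{proof}[Proof of Theorem~\ref{thm:continuous}]
Write $R=\sys^\alpha(M)$ and $V=\Vol(M)$, and let $x_1,\dots,x_N$ be the centers of the balls. Fix a small $\delta>0$. Choose smooth functions $f_i$ with $|f_i-d(x_i,\cdot)|<\delta$ and $|\nabla f_i|\le1+\delta$.

We choose radii $r_i$ in the interval $I=(R/4+\delta,R/2-\delta)$ one at a time. Let $M_i$ be the set on which $f_j\ge r_j$ for all $j<i$, and put
\[
w_i(r)=\frac VN+\Vol\bigl(M_i\cap\{f_i<r\}\bigr).
\]
This function is non-decreasing and takes values between $V/N$ and $V/N+V$, so $\int_Iw_i'/w_i\le\log(1+N)$. By the co-area formula, a set of radii $r_i\in I$ of positive measure satisfies
\[
\Area\bigl(M_i\cap\{f_i=r_i\}\bigr)\le(1+\delta)w_i'(r_i)\le\frac{(1+\delta)\log(1+N)}{R/4-2\delta}\,w_i(r_i).
\]
By Sard's theorem we may also require that $\{f_i=r_i\}$ be a smooth hypersurface, transverse to all intersections of the earlier ones. The sets $M_i\cap\{f_i<r_i\}$ partition $M$, so $\sum w_i(r_i)=2V$. The polyhedron $H=\bigcup_i(M_i\cap\{f_i=r_i\})$ therefore has area at most $(8+O(\delta))V\log(1+N)/R$.

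The least index $i$ with $f_i<r_i$ is locally constant on $M\setminus H$. So each component of $M\setminus H$ lies in an open ball of radius $R/2$. A loop in such a ball is a sum of loops shorter than $R$, obtained by joining its points to the center. Thus $\alpha$ vanishes on $M\setminus H$, and by \eqref{eq:dual} the polyhedron $H$ supports a cycle dual to $\alpha$. Letting $\delta\to0$ proves the first estimate.

For the second, take a maximal set of points at pairwise distances greater than $R/4\ge1/2$. The closed balls of radius $R/4$ about them cover $M$. The balls of radius $1/4$ about them are disjoint, so $N\le V/v$.
\end{proof}

The next proof pulls back a metric from a polyhedron, in the manner of Babenko~\cite{Bab}.

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Fix a metric $g_0$ on $M$ with $\sys_1\ge2$. Let $\Gamma$ be a connected $4$-regular graph of large girth $s$, with $E$ edges. Put $\lambda=2/s$. Since $E$ is at least exponential in $s$, we may assume $E\lambda^n\ge1$.

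Label the edges by independent uniformly random elements of $H_1(M)$. Each non-zero $\alpha\in H^1(M)$ turns the labels into a uniformly random cochain on $\Gamma$. There are at most $2^{E/2}$ coboundaries, and at most $2^{0.3E}$ cochains of weight at most $E/20$. So for large $E$ there is a labeling for which none of these cochains is within distance $E/20$ of a coboundary. Send the vertices of $\Gamma$ to one point and the edges to loops representing their labels. Perturb this map to an embedding $\Gamma\subset M$ in which all edges have length at least $\lambda$. Now, for each $\alpha\neq0$, every cocycle on $\Gamma$ representing $\alpha|_\Gamma$ has weight at least $E/20$.

Let $U$ be a regular neighborhood of $\Gamma$. Give it a metric $h$ assembled from standard $0$- and $1$-handles, so that its volume is $\lesssim E$. There is a uniformly Lipschitz retraction $p\co U\to\Gamma$, where the edges of $\Gamma$ have unit length. If $z$ is a non-trivial $(n-1)$-cycle in $M$, dual to $\alpha$, then the relative cycle $z\cap U$ is dual to $\alpha|_U$. The Federer--Fleming deformation and Lemma~\ref{lem:dual} give
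\begin{equation}
\label{eq:area}
\Area_h(z\cap U)\gtrsim E.
\end{equation}

Form the polyhedron $Y=M\cup(\Gamma\times[0,4])$ by gluing $\Gamma\times\{4\}$ to $\Gamma\subset M$. Define a metric $g_Y$ as $g_0$ on $M$ and as $dt^2+\gamma_t$ on the cylinder. Here $\gamma_0$ gives all edges length $\lambda$, the metrics $\gamma_t$ increase with $t$, and $\gamma_t=g_0|_\Gamma$ for $t\ge2$. A loop of length less than $2$ lies in $M\cup(\Gamma\times[2,4])$ or in $\Gamma\times[0,4]$. These sets deformation retract, without increasing lengths, to $M$ and to $\Gamma\times\{0\}$ respectively. Hence $\sys_1(Y)\ge2$.

A regular neighborhood of $\Gamma$ is a mapping cylinder over $\Gamma$. So there is a piecewise smooth map $F\co M\to Y$, homotopic to the inclusion, which equals $(p,0)$ on $U$, sends a collar around $U$ into $\Gamma\times[0,4]$, and sends the rest of $M$ injectively into $M$. Let $\eta=(E\lambda)^{-1/(n-1)}$, and note that $\eta\le\lambda$. Consider the semi-definite form $q$ equal to $F^*g_Y+\eta^2h$ on $U$ and to $F^*g_Y$ elsewhere.

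On $U$, the form $F^*g_Y$ has rank at most $1$ and is $\lesssim\lambda^2h$. So $U$ has $q$-volume $\lesssim E\eta^{n-1}(\eta+\lambda)\le2$. On the collar, $q$ has rank at most $2<n$, so the collar has volume zero. The rest has volume at most $\Vol(M,g_0)$. Since $q$ is piecewise continuous, some smooth Riemannian metric $g\ge q$ has volume at most $\Vol(M,q)+1$, which is bounded independently of $s$. The homotopy equivalence $F$ is $1$-Lipschitz for $g$, so $\sys_1(M,g)\ge2$. Finally, \eqref{eq:area} gives
\[
\sys_{n-1}(M,g)\gtrsim E\eta^{n-1}=s/2.\qedhere
\]
\end{proof}

\section{Generalization to higher systoles}
\label{sec:higher}

By symmetry we assume $2\le k\le n/2$. Our manifolds will be boundaries, and we bound their systoles with the following observation.

\begin{lemma}[Cycles on the boundary]
\label{lem:boundary}
Let $N$ be a compact triangulated $(n+1)$-manifold of bounded degree. Let $z$ be a non-trivial $j$-cycle in $\partial N$ that bounds a chain $b$ in $N$. Then $N$ has a non-trivial $(n-j)$-cocycle of weight $\lesssim|b|$.
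\end{lemma}
\begin{proof}
The class of $b$ in $H_{j+1}(N,\partial N)$ is non-zero, since it maps to $[z]$. Apply Lemma~\ref{lem:dual}.
\end{proof}

\subsection*{Mapping tori}
We first prove Theorem~\ref{thm:higher} with the logarithmic factor. Mapping tori of isometries go back to the examples of Gromov~\cite{Gro} and Freedman~\cite{Fre}, and their algebraic counterparts are the codes of~\cite{HHO,PK1}. The estimate in Lemma~\ref{lem:PK} is due to Panteleev and Kalachev~\cite{PK1}. The additional task here is to realize such a code by a manifold of low dimension with no other small cycles.

Let $m$ be large, let $\ell=2^m-1$, and let $G=\Z/\ell$ have generator $T$. We write $x\lessapprox y$ for $x\le m^Cy$, where $C$ depends only on $n$. A statement about \emph{small} vectors is asserted for all vectors of weight at most $\ell/m^C$, for a suitable such $C$. We consider $\Z/2$-vector spaces with bases that $G$ permutes freely, in $\lessapprox1$ orbits. An equivariant linear map $P$ between them is \emph{sparse} if $|Px|\lessapprox|x|$ for all $x$; its transpose is then sparse too. It is \emph{expanding} if in addition $|x|\lessapprox|Px|$ for small $x$.

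\begin{lemma}[Twisted cycles]
\label{lem:PK}
Let $P$ be expanding, and let $x,y$ be small vectors with $Px=(1+T)y$. Then $x=(1+T)z$ and $y=Pz$ for some $z$ with $|z|\lessapprox|y|$.
\end{lemma}
\begin{proof}
Choose $2\le K\lessapprox1$ such that $|Pv|\le K|v|$ for all $v$, and $|v|\le K|Pv|$ whenever $|v|\le\ell/K$. Assume $|x|+|y|\le\ell/(3K^2)$. Put $x_j=(1+T+\dots+T^{j-1})x$, so that $Px_j=(1+T^j)y$ has weight at most $2|y|$. If $|x_j|\le2K|y|$, then $|x_{j+1}|\le2K|y|+|x|\le\ell/K$, and expansion improves this to $|x_{j+1}|\le2K|y|$. So this bound holds for all $j$.

The vector $x_\ell$ is invariant and has weight less than $\ell$, so it is zero. Hence $x=(1+T)z$, where we may choose $z$ to occupy at most half of each orbit. An orbit on which $z$ has weight $w$ contributes $2w(1-w/\ell)\ge w$ to the average over $j\in G$ of $|(1+T^j)z|=|x_j|$. Thus $|z|\le2K|y|$. The vector $y+Pz$ is invariant and has weight less than $\ell$, so it is zero.
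\end{proof}

The matrix we need is the check matrix of an expander code~\cite{SS} on a random abelian Cayley graph~\cite{AR}.

\begin{lemma}[An expanding matrix]
\label{lem:matrix}
There is an expanding matrix $P=[P_1\ P_2]$ such that $P_1$ has $m$ orbits of columns, the transpose $P_2^{\mathsf T}$ is expanding, and the map induced by $P_2$ on the quotients by $G$ is injective but not surjective.
\end{lemma}
\begin{proof}
Let $d=2r-1$, where $r$ is a large constant multiple of $m$. By Hoeffding's inequality and a union bound, there are $a_1,\dots,a_d\in G$ with $|\sum_i\chi(a_i)|\le d/10$ for all non-trivial characters $\chi$. Take a left and a right copy of $G$, and let the edge $(g,i)$ join the left vertex $g$ to the right vertex $g+a_i$. By the expander mixing lemma, a left set $S$ and a right set $S'$ span at most $d|S||S'|/\ell+(d/10)\sqrt{|S||S'|}$ edges. Consequently,
\begin{equation}
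\label{eq:mixing}
\text{a vertex set $U$ with $|U|\le\ell/10$ spans at most $d|U|/10$ edges.}
\end{equation}

Choose distinct non-zero $t_1,\dots,t_d$ in the field $\F$ with $2^m$ elements. We first define $P$ over $\F$. Its columns are the edges. Each left vertex has rows numbered $0,\dots,r-1$, and each right vertex has rows numbered $r,\dots,2r-1$. The edge $(g,i)$ has the entry $t_i^j$ in row $j$ of each of its endpoints, and zeros elsewhere. Let $P_1$ consist of the columns with $i=1$. On the quotients by $G$, the map $P_2$ becomes a Vandermonde matrix with $d+1$ rows and $d-1$ columns, which is injective but not surjective.

Let $x$ be supported on $s\le\ell/20$ edges, with set of endpoints $U$. By \eqref{eq:mixing}, $s\le d|U|/10$. Any $r$ columns at a vertex are independent on the rows of that vertex. So a vertex of $U$ at which $Px$ vanishes meets more than $d/2$ edges of the support. There are at most $4s/d\le0.4|U|$ such vertices. Hence $Px$ has at least $0.6|U|\ge6s/d$ non-zero entries.

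Now let $y$ be a vector indexed by rows that is non-zero exactly at the vertices of $U$, where $|U|\le\ell/10$. A vertex of $U$ contributes $f(t_i)$ or $t_i^rf(t_i)$ to the entry of $P_2^{\mathsf T}y$ on its $i$th edge, where $f\neq0$ is a polynomial of degree less than $r$. This contribution is non-zero for at least $r-1$ indices $i\ge2$. Cancellation occurs only on edges spanned by $U$. By \eqref{eq:mixing}, $P_2^{\mathsf T}y$ has at least $(r-1-d/5)|U|\ge|U|$ non-zero entries, while $y$ has at most $r|U|$.

Finally, write $P$ as a binary matrix in a basis of $\F$ over $\Z/2$. The binary transpose is the transpose over $\F$ written in the trace-dual basis. Weights change by a factor of at most $m$.
\end{proof}

We now build a $k$-complex $X$ with a free $G$-action. Let $A$ be the Cayley $2$-complex of the presentation
\[
G=\langle s_i,\ i\in\Z/m\mid s_{i+1}=s_i^2\rangle,\qquad s_i=T^{2^i}.
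\]
Its $1$-skeleton has diameter at most $m$. The quotient $A/G$ has the mod~$2$ homology of a point, since its boundary map from faces to edges is bijective. Perform the following steps equivariantly.
\begin{itemize}
\item For each row of $P$, attach a sphere $S^{k-1}$ at a vertex of $A$.
\item For each column of $P_2$, attach a $k$-cell along the sum of the spheres occurring in that column, each joined to a base vertex by an edge path of length at most $m$.
\item If $k=2$, match the $m$ orbits of $2$-cells of $A$ with the $m$ orbits of columns of $P_1$. Multiply the attaching loop of each of these cells by the loop that the previous step would associate with its column.
\end{itemize}
For $k\ge3$, the cellular chain complex of $X$ is the direct sum of that of $A$ and the two-term complex $P_2$, placed in degrees $k$ and $k-1$. For $k=2$, the top boundary map is
\[
\partial(x_1,x_2)=(\partial_Ax_1,\ P_1x_1+P_2x_2),
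\]
which is expanding because $P$ is. In both cases the cochains of $A$ form a subcomplex of the cochains of $X$, and the quotient is the two-term complex $P_2^{\mathsf T}$. Lemma~\ref{lem:matrix} and the acyclicity of $A/G$ give
\begin{equation}
\label{eq:quotient}
H_k(X/G)=0,\qquad H_{k-1}(X/G)\ne0.
\end{equation}

For a complex $Y$ with a free $G$-action, let $Y_T$ be the mapping torus of $T$. Its $j$-chains are pairs $(x,y)\in C_j(Y)\oplus C_{j-1}(Y)$, with
\[
\partial(x,y)=(\partial x+(1+T)y,\ \partial y).
\]
Since $\ell$ is odd, $C_*(Y)$ splits into its invariant part, on which $1+T$ is zero, and a complement, on which $1+T$ is invertible. Therefore
\begin{equation}
\label{eq:torus}
H_j(Y_T)\cong H_j(Y/G)\oplus H_{j-1}(Y/G).
\end{equation}

\begin{lemma}[No small classes]
\label{lem:torus}
Let $j\ge k$. Every small $j$-cycle $z$ in $X_T$ bounds a chain of weight $\lessapprox|z|$, and every small $j$-cocycle is a coboundary.
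\end{lemma}
\begin{proof}
The complex $X_T$ has dimension $k+1$, and $H_{k+1}(X_T)=0$ by \eqref{eq:quotient} and \eqref{eq:torus}. So there are no non-zero cycles and no cohomology in degrees above $k$, and we may assume $j=k$. Similarly, the $3$-complex $A_T$ has the homology of a circle, so it has no non-zero cycles in degrees $3$ and higher.

Let $(x,y)$ be a small $k$-cycle, so that $\partial x=(1+T)y$. If $k=2$, apply Lemma~\ref{lem:PK} to the expanding map $\partial$. If $k\ge3$, the component of the cycle in $A_T$ is zero, and we apply the lemma to $P_2$. In both cases $(x,y)=\partial(0,w)$ with $|w|\lessapprox|y|$.

Let $(u,v)$ be a small $k$-cocycle. Its image $(\bar u,\bar v)$ modulo the cochains of $A_T$ satisfies $P_2^{\mathsf T}\bar v=(1+T^{-1})\bar u$. By Lemma~\ref{lem:PK}, applied with the generator $T^{-1}$, this image is a coboundary. So the class of $(u,v)$ comes from $H^k(A_T)=0$.
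\end{proof}

The degree of $X$ grows with $m$, so we must reduce it before thickening.

\begin{lemma}[Degree reduction]
\label{lem:degree}
There is an $n$-dimensional handlebody $W$ with a free $G$-action, built from finitely many models independent of $m$ as in Lemma~\ref{lem:thick}, that has $\lessapprox\ell$ simplices and whose chain complex is homotopy equivalent to that of $X$ by sparse maps and sparse homotopies.
\end{lemma}
\begin{proof}
The attaching maps of $X$ can be taken to be simplicial maps from spheres with $\lessapprox1$ simplices. Using simplicial mapping cones as cells, we triangulate $Z=X/G$ with $\lessapprox1$ simplices and lift the triangulation to $X$. Each cell of $X$ lies in a cellular subcomplex with $\lessapprox1$ simplices. Equivariant cellular approximation respects these subcomplexes, so the simplicial and cellular chain complexes are sparsely equivalent.

After a barycentric subdivision, the vertices of $Z$ have types $0,\dots,k$, and the vertices of each simplex have distinct types. Number the vertices of each type by distinct integers in $[1,s]$, where $s\lessapprox1$. For a simplex $\sigma$, let $Q_\sigma$ be the set of $x\in[1,s]^{k+1}$ such that, for each type $a$ present in $\sigma$, the coordinate $x_a$ is the number of the corresponding vertex. This is a cube of dimension $k-\dim\sigma$, which we divide into unit cubes. Set
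\[
Z'=\bigcup_\sigma\sigma\times Q_\sigma\subset Z\times[1,s]^{k+1}.
\]
This is a $k$-complex with $\lessapprox1$ cells. A simplex $\sigma$ is determined by its set of types and any one point of $Q_\sigma$, so each vertex of $Z'$ lies in boundedly many cells. The preimage of a closed simplex $\sigma$ under the projection $Z'\to Z$ is $\bigcup_{\tau\subseteq\sigma}\tau\times Q_\tau$. It is contractible, because it retracts linearly to $\sigma\times\{x\}$ for any $x\in Q_\sigma$.

Apply Lemma~\ref{lem:thick} with $p=n\ge2k$ to the barycentric subdivision of $Z'$, and let $W$ be the $G$-cover induced from $X\to Z$. For a simplex $\sigma$ of $X$, let $W_\sigma$ be the union of the handles over $\sigma$ and its faces. These subcomplexes are contractible, have $\lessapprox1$ simplices, cover $W$, and satisfy $W_\sigma\cap W_\tau=W_{\sigma\cap\tau}$. The equivariant acyclic carrier theorem gives the required maps and homotopies.
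\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher} with the logarithmic factor]
Let $N=W_T$ and $M=\partial N=(\partial W)_T$. Subdividing prisms triangulates $N$ with bounded degree, and $\ell\lesssim\Vol(M)\lessapprox\ell$. The metric on $\partial W$ is lifted from $\partial W/G$, so $T$ is an isometry. After a fixed rescaling, the locally product metric on $M$ has bounded local geometry.

Since $H_1(N,M)=H^n(X_T)=0$, the manifold $M$ is connected. Since
\[
H_{k-1}(W/G,\partial W/G)=H^{n-k+1}(X/G)=0,
\]
the group $H_{k-1}(\partial W/G)$ maps onto $H_{k-1}(X/G)\neq0$. By \eqref{eq:torus}, $H_k(M)\ne0$.

The equivalence of Lemma~\ref{lem:degree} commutes with $T$, so it passes to mapping tori. Hence the conclusion of Lemma~\ref{lem:torus} holds for $N$. Let $j\in\{k,n-k\}$, and note that both $j$ and $n-j$ are at least $k$. A small non-trivial $j$-cycle in $M$ would bound a small chain in $N$. Lemma~\ref{lem:boundary} would then produce a small non-trivial $(n-j)$-cocycle in $N$, which is impossible. So both systoles of $M$ are at least $\ell/m^C$, and $m\lesssim\log\Vol(M)$.
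\end{proof}

\subsection*{Removing the logarithm}
Here we follow the plan of Freedman and Hastings~\cite{FH}, and lower the dimensions by means of the Hurewicz theorem.

Panteleev and Kalachev~\cite{PK2} construct complexes $E_{k+1}\to E_k\to E_{k-1}$ over $\Z/2$ with the following properties. The total dimension $s$ is arbitrarily large, the rows and columns have bounded weight, the middle homology is non-zero, and all non-trivial cycles and cocycles in the middle degree have weight $\gtrsim s$. These complexes are tensor products, over a group ring, of two two-term complexes. Lifting both factors with coefficients $0$ and $1$ and inserting the usual sign lifts $E$ to a complex over $\Z$ whose rows and columns have bounded $\ell^1$-norm. We discard generators of $E_{k+1}$ until the top map is injective modulo $2$, keeping its image unchanged.

\begin{proof}[Proof of Theorem~\ref{thm:higher} with $C=0$]
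Suppose first that $3\le k<n/2$. Let $\Gamma$ be the bipartite graph on the generators of $E_k$ and $E_{k-1}$ whose edges record the non-zero entries of the integral boundary map. Attach a sphere $S^{k-1}$ at each generator of $E_{k-1}$. For each generator $e$ of $E_k$, attach a $k$-cell to the union of the star of $e$ and the adjacent spheres, with degrees given by $\partial e$.

For each generator $f$ of $E_{k+1}$, let $\Gamma_f$ be the union of the stars of the generators occurring in $\partial f$, and attach a cone over $\Gamma_f$. This cone, the spheres at its vertices, and the $k$-cells of $\partial f$ form a $(k-2)$-connected complex of bounded size, in which $\partial f$ is an integral cycle. As $k-1\ge2$, the Hurewicz map of this complex is onto in degree $k$. So we can attach a $(k+1)$-cell to it with boundary $\partial f$.

Call the result $X$. Its cellular chain complex is the direct sum of $E$ and a complex in degrees at most $2$. Only finitely many local configurations occur, so $X$ has a triangulation of bounded degree with $\lesssim1$ simplices per cell. Thicken it to a handlebody $N$ of dimension $n+1\ge2(k+1)$, and let $M=\partial N$. Then $\Vol(M)\lesssim s$. Also $H_k(M)\neq0$, because $H_k(N,M)=H^{n+1-k}(X)=0$.

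The cellular complex of $X$ has no non-zero cycles and no cohomology above degree $k$. In particular $H^{n-k}(N)=0$. By Lemma~\ref{lem:boundary}, a non-trivial $k$-cycle of $M$ stays non-trivial in $N$, so its weight is $\gtrsim s$. Any $(n-k)$-cycle $z$ of $M$ maps to zero in the cellular complex of $X$, so it bounds a chain of weight $\lesssim|z|$ in $N$. If $z$ is non-trivial in $M$, Lemma~\ref{lem:boundary} gives a non-trivial $k$-cocycle of weight $\lesssim|z|$, and so $|z|\gtrsim s$. If $M$ is disconnected, we keep a component with $H_k\ne0$.

It remains to treat $n=2k\ge8$. Let $M'$ be the example just built for the systoles of dimensions $k-1$ and $k$ in dimension $2k-1$. Put $M=M'\times S^1$, with a circle of bounded length. A $k$-cycle $z$ in $M$ projects to a $k$-cycle in $M'$ and meets a generic slice in a $(k-1)$-cycle, both of weight $\lesssim|z|$. If $z$ is non-trivial, so is one of these two, by the K\"unneth formula. Hence $\sys_k(M)\gtrsim\Vol(M)$.
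\end{proof}

\end{document}
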